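# Finite-time blow-up for the two-dimensional ideal MHD equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite-energy classical solutions of the ideal incompressible MHD equations on $\mathbb R^2$ that blow up in finite time. There is no force and no boundary. The data lie in $H^{2+\alpha}\subset C^{1,\alpha}$ for a fixed $\alpha>0$, a class in which the equations are locally well posed. The initial velocity is smooth. The initial magnetic field is arbitrarily small, compactly supported, and smooth except at one point.

## 1. Introduction

We study

$$u_t+u\cdot\nabla u+\nabla p=b\cdot\nabla b,\qquad b_t+u\cdot\nabla b=b\cdot\nabla u,\qquad \nabla\cdot u=\nabla\cdot b=0 \tag{1.1}$$

on $\mathbb R^2$, with points $z=(x,y)$. The system is locally well posed in $H^s$ for $s>2$ [1, 2]. When $b=0$ it is the 2D Euler equation, whose solutions are global. Whether solutions with $b\neq0$ are global is a long-standing question. Paicu and Zhu [3] call it "outstandingly open" and present the theory of partially dissipative MHD as a way to approach it.

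### Previous results

Global regularity for large data holds with full dissipation [4], with mixed partial dissipation [5], and with magnetic diffusion $(-\Delta)^\beta$, $\beta>1$, alone [6]. For horizontal viscosity and horizontal magnetic diffusion, Cao, Regmi and Wu [7] proved conditional regularity, and Paicu and Zhu [3] treated small data on $\mathbb T\times\mathbb R$. The recent preprint [8] announces the large-data result on $\mathbb R^2$.

For the ideal system, small localized perturbations of a nonzero constant field are global [9]. There is also a continuation criterion of Beale–Kato–Majda type [10], and certain self-similar singularities are excluded [11]. Blow-up is known for reduced models [12, 13].

In three dimensions, (1.1) inherits the singularities of the Euler equations. These were constructed for $C^{1,\alpha}$ data in [14, 15], and for smooth data in the preprints [16, 17]. In two dimensions a singularity must be caused by the magnetic field. To our knowledge, no finite-energy blow-up for the planar system was known in any class of local well-posedness.

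### The result

**Theorem 1.** There is $\alpha>0$ with the following property. For every $\delta>0$ there are divergence-free fields $u_0,b_0$ on $\mathbb R^2$ such that:

1. $u_0\in H^\infty$ and $\operatorname{curl}u_0\in C_c^\infty$.
2. $b_0$ is compactly supported, is smooth outside the origin, and satisfies $\|b_0\|_{H^{2+\alpha}}\le\delta$.
3. The maximal solution $(u,b)\in C([0,T^*);H^{2+\alpha})$ of (1.1) has $T^*\le1$, and
$$\limsup_{t\uparrow T^*}\int_0^t\partial_xu_1(t',0)\,dt'=+\infty,\qquad \liminf_{t\uparrow T^*}\int_0^t\partial_xu_1(t',0)\,dt'=-\infty .$$

By the scaling $(u,b)\mapsto\lambda(u,b)(\lambda t,z)$, blow-up also occurs for data that are arbitrarily small in $H^{2+\alpha}$.

The sign of the coupling is essential. Reversing it gives the tropical climate model of [3], in whose inviscid form the sum and difference of the two fields each solve the 2D Euler equation.

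Our exponent $\alpha$ is very small. We do not settle the case $b_0\in C^\infty$.

### The mechanism

Write $b=\nabla^\perp\psi$, where $\nabla^\perp=(-\partial_y,\partial_x)$. Put $\omega=\operatorname{curl}u$ and $\{f,g\}=f_xg_y-f_yg_x$. Then (1.1) reads

$$\omega_t+u\cdot\nabla\omega=\{\psi,\Delta\psi\},\qquad \psi_t+u\cdot\nabla\psi=0,\qquad u=\nabla^\perp\Delta^{-1}\omega .$$

We take $\omega$ and $\psi$ odd in $x$ and odd in $y$. The linearized flow at the origin is then $(e^{\mu}x,e^{-\mu}y)$, where

$$\mu(t)=\int_0^t\partial_xu_1(t',0)\,dt'.$$

We call $\mu$ the *history* of the solution. A weak field $\psi_0$ carried by this linear flow creates, in Lagrangian labels, the vorticity

$$\int_0^t\big(e^{2\mu}\{\psi_0,\partial_y^2\psi_0\}+e^{-2\mu}\{\psi_0,\partial_x^2\psi_0\}\big)\,dt' .$$

Suppose $\mu$ rises to $L$ and returns to $0$. A field of size $e^{-L}$ then returns to its initial state, but leaves behind vorticity of order one. We shape the field so that this vorticity drives a new excursion of $\mu$. The new excursion has the opposite sign, has height at least $1.08L$, and is shorter by a fixed factor. It activates the next piece of the field, which lies much closer to the origin.

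Cascades of layers at separated scales are due to Córdoba, Martínez-Zoroa and Zheng [15]. We also use the leading term of the Biot–Savart law identified by Kiselev and Šverák [18], and Elgindi's idea [14] of spreading weak vorticity over many scales. Our stability estimate is based on the displacement formulation of Frieman and Rotenberg [19]. As in Grenier [20], we combine it with approximate solutions of high order.

### Conventions

We use the following standard local theory for $s>2$ [1, 2]. Solutions are unique, continue while their $H^s$ norm is bounded, and satisfy

$$\|(u,b)(t)\|_{H^s}\le\|(u,b)(0)\|_{H^s}\exp\Big(C\int_0^t\|\nabla(u,b)\|_{L^\infty}\Big). \tag{1.2}$$

If data converge in $H^s$, the solutions converge in $H^{s'}$, $s'<s$, uniformly on compact subintervals of the lifespan of the limit. This follows from (1.2), the $L^2$ estimate for differences, and interpolation.

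All time intervals are contained in $[0,1]$. A pair $(u,b)=(\nabla^\perp\Delta^{-1}\omega,\nabla^\perp\psi)$ is *regular* if $\omega$ and $\psi$ are odd in each variable, smooth and compactly supported in space, and Lipschitz in time together with all spatial derivatives. For a regular pair $|\nabla^ku|=O(|z|^{-3-k})$, so $u\in H^\infty$. Solutions of (1.1) with regular data stay regular.

## 2. Stability when the current is large

In our construction $\|\nabla b\|_{L^\infty}$ is exponentially large in $L$, so the usual energy estimate cannot be used. We show that exponential growth of errors is governed instead by

$$\Gamma(u,b)=\|\nabla u\|_{L^\infty}+\|\nabla(b\cdot\nabla b)\|_{L^\infty}^{1/2}+\|(b\cdot\nabla)\nabla u\|_{L^\infty}^{1/2}.$$

Let $\langle z\rangle=(1+|z|^2)^{1/2}$ and

$$\|g\|_k=\|\nabla g\|_{L^\infty}+\sum_{i=2}^k\|\langle z\rangle^{i-2}\nabla^ig\|_{L^2}.$$

If $g(0)=0$, Sobolev's inequality on dyadic annuli gives

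$$|\nabla^ig|\le C\|g\|_k\langle z\rangle^{1-i},\qquad 0\le i\le k-2. \tag{2.1}$$

The *zoom* $g\mapsto r^{-1}g(r\,\cdot)$, with $r\le1$, preserves (1.1), $\Gamma$ and $\mu$. It does not increase $\|\cdot\|_k$.

Let $M\ge2$, and let $\sigma$ be a nondecreasing step function with $1\le\sigma\le M$ and $\int_0^T\sigma\le\log M$. A regular pair is *$(M,\sigma)$-controlled* if, on $[0,T]$,

$$\Gamma(u,b)\le\sigma,\qquad\|(u,b)\|_4\le M,\qquad\|(u,b)(0)\|_8\le M,\qquad\|\nabla b(0)\|_{L^\infty}\le1 .$$

Constants in this section are absolute.

**Lemma 2.1.** An $(M,\sigma)$-controlled solution of (1.1) satisfies $\|(u,b)\|_8\le M^C$.

*Proof.* Let $Y(t,a)$ be the flow of $u$ and let $\partial_\parallel=b_0\cdot\nabla_a$. Then

$$b\circ Y=\partial_\parallel Y,\qquad Y_{tt}=\partial_\parallel^2Y-\nabla p\circ Y .$$

The maps $Y^{\pm1}$ preserve area, fix $0$, and are $M$-Lipschitz. Differentiating $Y_t=u\circ Y$ two, three and four times, and applying Gronwall's lemma each time, gives $\|Y\|_4\le M^C$.

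Fix $5\le k\le8$ and assume $\|(u,b,Y)\|_{k-1}\le M^C$. We have $\Delta p=\operatorname{tr}(\nabla b)^2-\operatorname{tr}(\nabla u)^2$ and $\|\nabla^3p\|_{L^2}=\|\nabla\Delta p\|_{L^2}$. Interior elliptic estimates on dyadic annuli therefore give

$$\|\langle z\rangle^{i-2}\nabla^{i+1}p\|_{L^2}\le\begin{cases}M^C,&2\le i<k,\\ M^C(1+\|(u,b)\|_k),&i=k.\end{cases} \tag{2.2}$$

Write $\|g\|_*=\|\langle a\rangle^{k-2}g\|_{L^2}$, and call $g$ *negligible* if $\|g\|_*\le M^C$. Consider a product of derivatives of $u,b,Y$ of orders $1\le i_l\le k-1$ with $\sum(i_l-1)=k-1$, where Eulerian factors are composed with $Y$. It is negligible by the Hölder and Sobolev inequalities. Indeed, a factor of order $k-1$ is accompanied only by first derivatives and one second derivative, to which (2.1) applies. By (2.2), derivatives of $\nabla p$ of orders $2,\dots,k-1$ are also allowed as factors.

For each multi-index $I$ with $|I|=k$, put

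$$A=\nabla u\circ Y,\qquad \xi=\partial^IY,\qquad\eta=\partial^I\partial_\parallel Y,\qquad w=\xi_t-A\xi,$$

$$\Pi=\partial^I(\nabla p\circ Y)-(\nabla^2p\circ Y)\xi,\qquad\mathcal C=[\partial^I,\partial_\parallel].$$

Since $A_t+A^2=(\nabla(b\cdot\nabla b)-\nabla^2p)\circ Y$, we obtain

$$\begin{aligned}
\xi_t&=w+A\xi,\\
\eta_t&=\partial_\parallel w+A\eta+(\partial_\parallel A)\xi+\mathcal CY_t-A\,\mathcal CY,\\
w_t&=\partial_\parallel\eta-Aw-(\nabla(b\cdot\nabla b)\circ Y)\xi+\mathcal C\partial_\parallel Y-\Pi .
\end{aligned} \tag{2.3}$$

Here $|A|\le\sigma$ and $|\partial_\parallel A|\le\sigma^2$. Since $|\nabla b_0|\le1$, each commutator $\mathcal Cg$ in (2.3) is bounded by $C|\nabla^kg|$ plus a negligible term. Define

$$E=\sum_I\big(\|\xi\|_*^2+\sigma^{-2}\|w\|_*^2+\sigma^{-2}\|\eta\|_*^2\big).$$

By the chain rule, up to negligible terms,

$$w=(c_I^J\partial^Ju)\circ Y,\qquad\Pi=(c_I^J\partial^J\nabla p)\circ Y,\qquad\eta=(c_I^J\partial^Jb)\circ Y+(\nabla b\circ Y)\xi ,$$

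with summation over $|J|=k$. The matrix $(c_I^J)$ is the $k$-th symmetric power of $\nabla Y\circ Y^{-1}$. It and its inverse are bounded by $M^C$, and $|\nabla c_I^J|\le M^C\langle z\rangle^{-1}$. In particular,

$$\|(u,b,Y)\|_k\le M^C(1+E^{1/2}).$$

In the weighted inner product of $\Pi$ and $w$, write the product of the leading terms in Eulerian variables and integrate the gradient by parts. Since $\nabla\cdot\partial^Ju=0$, the derivative falls on the coefficients or the weight. By (2.2), the whole inner product is at most $M^C(1+E^{1/2})$ in absolute value.

The terms $\partial_\parallel w$ and $\partial_\parallel\eta$ cancel after integration by parts, up to $C\|w\|_*\|\eta\|_*$, because $|b_0(a)|\le|a|$. Thus (2.3) gives

$$E'\le C\sigma E+M^C(1+E^{1/2})$$

between the jumps of $\sigma$. At the jumps $E$ does not increase. Hence $E\le M^C$, which completes the induction. ∎

**Proposition 2.2.** There is $C_*$ with the following property. Let $(\bar u,\bar b)$ be $(M,\sigma)$-controlled, with $\|(\bar u,\bar b)\|_8\le M$. Suppose that

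$$\bar u_t+\bar u\cdot\nabla\bar u-\bar b\cdot\nabla\bar b+\nabla\bar p=f,\qquad\bar b_t+\bar u\cdot\nabla\bar b-\bar b\cdot\nabla\bar u=g,$$

$$\delta:=\sup_t\big(\|f\|_{L^2}+\|\langle z\rangle g\|_{H^2}\big)\le M^{-C_*}.$$

Then the solution of (1.1) with the same data exists on $[0,T]$, and

$$\|(u-\bar u,b-\bar b)\|_4\le M^{-1},\qquad\Gamma(u,b)\le\Gamma(\bar u,\bar b)+M^{-1}.$$

*Proof.* We use a continuity argument with the hypothesis

$$\mathcal D:=\sum_{i=0}^4\|\langle z\rangle^{i-2}\nabla^i(u-\bar u,b-\bar b)\|_{L^2}\le M^{-C_0}.$$

For $C_0$ large, this implies both conclusions, by Sobolev's inequality and (2.1). It also makes $(u,b)$ a $(3M,\sigma+1)$-controlled solution. So the solution can be continued, and Lemma 2.1 applies.

Let $\tilde b$ solve $\tilde b_t+\bar u\cdot\nabla\tilde b=\tilde b\cdot\nabla\bar u$ with datum $b_0$. Transport estimates, applied successively to derivatives of order $0,1,2$, give $\|\langle z\rangle(\tilde b-\bar b)\|_{H^2}\le M^C\delta$. Thus $(\bar u,\tilde b)$ solves the momentum equation with a residual $\tilde f$ satisfying $\|\tilde f\|_{L^2}\le M^C\delta$.

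Let $X,Y$ be the flows of $\bar u,u$. Put $\xi=X-Y$ and $w=\bar u-u$. For $C_0$ large, the hypothesis gives $|\xi|\le M^{-3}\langle Y\rangle$. We have

$$w_t+\bar u\cdot\nabla w+w\cdot\nabla u+\nabla(\bar p-p)=\tilde b\cdot\nabla\tilde b-b\cdot\nabla b+\tilde f .$$

Moreover,

$$(\tilde b\cdot\nabla\tilde b-b\cdot\nabla b)\circ X=\partial_\parallel^2\xi+O(\sigma^2|\xi|),\qquad w\circ X=\xi_t-\big(u(X)-u(Y)\big),$$

and

$$\partial_\parallel\big(u(X)-u(Y)\big)=\nabla u(X)\partial_\parallel\xi+\big(\nabla u(X)-\nabla u(Y)\big)b(Y)=O(\sigma|\partial_\parallel\xi|+\sigma^2|\xi|).$$

For the last bound, integrate along the segment from $Y$ to $X$, and replace $b(Y)$ by the value of $b$ on the segment. This produces $(b\cdot\nabla)\nabla u$, with an error at most $CM^2|\xi|^2/\langle Y\rangle\le C|\xi|$.

Test the equation for $w$ with $w$ and integrate $\partial_\parallel$ by parts. The quantity

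$$E=\|\xi\|_{L^2}^2+\sigma^{-2}\big(\|w\|_{L^2}^2+\|\partial_\parallel\xi\|_{L^2}^2\big)$$

satisfies $E'\le C\sigma E+M^C\delta^2$ and $E(0)=0$. Also $|(\tilde b-b)\circ X|\le|\partial_\parallel\xi|+3M|\xi|$. Therefore $\|(u-\bar u,b-\bar b)\|_{L^2}\le M^C\delta$.

Interpolating with the $\|\cdot\|_8$ bounds on dyadic annuli gives $\mathcal D\le M^C\delta^{1/2}$. This improves the hypothesis if $C_*$ is large. ∎

## 3. The Biot–Savart law in logarithmic coordinates

In the open first quadrant we use coordinates $P=(\zeta,m)\in\mathbb R^2$ defined by

$$x=e^{-\zeta-m},\qquad y=e^{-\zeta+m},\qquad dx\,dy=2xy\,dP .$$

The derivatives $D_x=x\partial_x$ and $D_y=y\partial_y$ have constant coefficients in $P$. We write $|\cdot|_k$ for the $C^{k,1/2}(\mathbb R^2)$ norm in $P$, and $D$ for the gradient in $P$. The strain $U_\mu=\dot\mu(t)(x,-y)$ becomes the translation field $(0,-\dot\mu)$.

Let $\omega$ be smooth and compactly supported in $P$, and extend it oddly in $x$ and $y$. Let $V=V[\omega]=(V^\zeta,V^m)$ be the field $u=\nabla^\perp\Delta^{-1}\omega$ written in these coordinates. Define

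$$\lambda(\zeta)=\frac2\pi\int_{\zeta'<\zeta}\omega(\zeta',m')\operatorname{sech}^2(2m')\,d\zeta'dm' .$$

Note that $|\lambda'|\le|\omega|_0$.

**Lemma 3.1.**

(a) For $k\ge0$ we have $|V^\zeta|_k\le C_k|\omega|_k$ and $|V^m|_k\le C_k(|\omega|_k+\sup|\lambda|)$. For $k\ge1$ we have $|DV|_{k-1}\le C_k|\omega|_k$.

(b) We have $|V^m+\lambda(\zeta)|\le C(1+|m|)|\omega|_0$ and $\partial_xu_1(0)=\lambda(+\infty)$.

(c) If $\omega$ is supported in $\{|\zeta|\le R,\ |m|\ge\ell\}$, with $R\ge1$, then $|V|_k\le C_kRe^{-\ell/3}|\omega|_{2k+1}$.

(d) If $\omega$ is supported in $\{|P|\le R\}$, with $R\ge1$, then $\nabla u$, $D_x\nabla u$ and $D_y\nabla u$ are bounded by $CR|\omega|_2$.

*Proof.* Put $G=\partial_xu_1=\mathcal K*\omega$, where $\mathcal K=\mathrm{p.v.}\,xy/(\pi|z|^4)$. Changing variables gives $G(0)=\lambda(+\infty)$. By oddness,

$$\frac{u_1}x=\int_0^1G(\vartheta x,y)\,d\vartheta,\qquad\frac{u_2}y=-\int_0^1G(x,\vartheta y)\,d\vartheta,\qquad V=\frac12\Big(-\frac{u_1}x-\frac{u_2}y,\ \frac{u_2}y-\frac{u_1}x\Big). \tag{3.1}$$

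We estimate $G$ near a point $z_0$. By scaling and symmetry, assume $|z_0|=1$ and $x_0\ge y_0>0$. Let $\chi$ be a cutoff supported in $B(z_0,\frac12)$ and equal to $1$ on $B(z_0,\frac14)$.

The far part $\mathcal K*((1-\chi)\omega)$ has all derivatives of positive order bounded by $C_k|\omega|_0$ on $B(z_0,\frac18)$. Its value at $z_0$ is

$$\int_{|z|>1}\mathcal K\omega+O(|\omega|_0)=\lambda(0)+O(|\omega|_0).$$

For the near part, use the identity

$$D_y(\mathcal K*F)=\mathcal K*D_yF+((D_y+1)\mathcal K)*F . \tag{3.2}$$

It shows that $\partial_x^iD_y^l(\mathcal K*(\chi\omega))$, for $i+l\le k$, is a finite sum of terms $\mathcal K'*F$. Here $\mathcal K'$ is homogeneous of degree $-2$, smooth away from $0$, and odd in $x$. The function $F$ is supported in $B(z_0,\frac12)$. It is bounded and $\frac12$-Hölder in $x$, uniformly in $y$, with norm at most $C_k|\omega|_k$.

Decompose $\mathcal K'$ by radial cutoffs into pieces $\mathcal K_j$ supported where $|z|\sim2^{-j}$. Only $j\ge-C$ contribute on $B(z_0,\frac18)$. Both $\mathcal K_j$ and $\nabla\mathcal K_j$ have integral zero on every horizontal line. Hence

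$$|\mathcal K_j*F|\le C_k2^{-j/2}|\omega|_k,\qquad|\nabla\mathcal K_j*F|\le C_k2^{j/2}|\omega|_k .$$

The sum is therefore bounded and $\frac12$-Hölder in both variables $x,y$, and so also in $P$.

We have shown that $G-G(z_0)$ has $C^{k,1/2}$ norm at most $C_k|\omega|_k$ on a $P$-ball of fixed radius about any point $z_0$. Consequently

$$|G(\cdot+h)-G|_k\le C_k(1+|h|)|\omega|_k,\qquad G(z)=\lambda(-\log|z|)+O(|\omega|_0).$$

The integrals in (3.1) average translates of $G$ by vectors of length at most $|\log\vartheta|$. Thus $|V-(0,-G)|_k\le C_k|\omega|_k$. Since $-\log|z|=\zeta+O(1+|m|)$, parts (a) and (b) follow.

In case (c), the far part is at most $C\int|\omega||z|^{-2}\le CRe^{-2\ell}|\omega|_0$. The function $\chi\omega$ is supported in $|y|\le Ce^{-2\ell}$, so the near part is at most

$$C|\omega|_0\sum_j\min(2^{-j/2},2^je^{-2\ell})\le Ce^{-2\ell/3}|\omega|_0 .$$

Hence $\|V\|_{L^\infty}\le CRe^{-2\ell/3}|\omega|_0$. Interpolation with (a) at order $2k+1$ gives (c).

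For (d), use (3.2) and its analogue for $D_x$, applied to the kernels of $\nabla u$. Each quantity becomes a sum of multiples and classical singular integrals of $\omega$, $D_x\omega$ and $D_y\omega$. These functions are supported in $|z|\le e^{CR}$ and have Lipschitz constant at most $e^{CR}|\omega|_2$. Split each integral at distance $e^{-CR}$ from the singularity and use cancellation in the inner part. ∎

## 4. A control problem

A *program* is a function $W(s,m)$ of the following form. The interval $[0,S]$ is divided into consecutive intervals $I_i$, and $W(s,m)=\pm h_i(m)^2$ for $s\in I_i$, with $h_i\in C_c^\infty(\mathbb R;[0,1])$. We set $W=0$ for $s\notin[0,S]$. Given $q_0\in C^1[0,1]$, consider

$$\partial_tq(s,t)=\dot q_0(t)+\int_0^sW(s',q(s',t))\,ds',\qquad q(s,0)=q_0(0). \tag{4.1}$$

In the application, $q(s,\cdot)$ is the normalized history seen at logarithmic depth $s$.

Equation (4.1) is a Lipschitz ODE in $C[0,S]$, so it has a unique solution. The path $q(s,\cdot)$ depends only on the part of $W$ before $s$. We can therefore build programs one interval at a time, using

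$$\partial_sq(s,t)=\int_0^tW(s,q(s,t'))\,dt'.$$

Fix $H=e^{70}$ and $\rho=10^{-3}/H$.

**Lemma 4.1.** Suppose $q_0(0)=-0.1$ and $-0.01\le\dot q_0\le-\rho/50$. There is a program supported in $-0.45\le m\le-0.1$ for which $-1.11\le q\le0.21$, and for which $q_1=q(S,\cdot)$ satisfies

$$\dot q_1\le H\ \text{ on }[0,1],\qquad\dot q_1\ge0.04\ \text{ on }[\rho,1],\qquad-1.1\le q_1(\rho)\le-1.089,\qquad q_1(1)=0.2 .$$

The program has 16 intervals, uses two fixed profiles, and has length at most an absolute constant $S_*$.

*Proof.* Fix a nonzero profile $h_-$ supported in $[-0.1-\rho^2/50,-0.1]$. Fix a profile $h_+$ supported in $[-0.45,-0.2]$ and equal to $1$ on $[-0.42,-0.3]$.

A *drop* applies $W=-h_-^2$ until $q(s,1)=-0.4$. A *lift* applies $W=h_+^2$ until $q(s,1)=-0.3$. We alternate eight drops and eight lifts, starting with a drop. The last lift is continued until $q(s,1)=0.2$. Let $\ell$ denote the total length of the lifts performed so far. Then $\partial_tq\le\ell$ and $|\partial_tq|\le1+s$.

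During the first drop, $q\le q_0\le-0.1-\rho^2/50$ on $[\rho,1]$. So this part of the path is simply translated, and it ends in $[-0.4,-0.39]$.

The first lift has length at least $0.1$, because $\partial_sq\le1$. During its first $0.05$ units, the path on $[\rho,1]$ lies where $h_+=1$. Its slope there thus becomes at least $0.04$.

Later lifts do not decrease this slope. Each later drop begins with $q\le-0.3$ on $[\rho,1]$, so it translates this part of the path by exactly $-0.1$. In particular, $-0.01\le\partial_tq\le\ell$ on $[\rho,1]$ throughout.

We next show that the steps terminate, with bounded length. During a drop the path crosses the support of $h_-$, so

$$-\partial_sq(s,1)\ge(1+s)^{-1}\int h_-^2\,dm.$$

Hence a drop multiplies $1+s$ by a bounded factor.

During a lift, as long as $1+\ell\le H$, we have $q(s,\rho)\le-0.39+H\rho<-0.38$ and $q(s,1)\ge-0.4$. So the path meets $[-0.4,-0.38]$ at some time in $[\rho,1]$. It then spends a time at least $0.02/(1+\ell)$ where $h_+=1$, and therefore $\partial_sq(s,1)\ge0.02/(1+\ell)$. The lifts must raise $q(s,1)$ by $1.3$ in total. They are thus complete while $1+\ell\le e^{65}<H$.

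The last seven drops lower $q(s,\rho)$ by $0.7$. All the lifts together raise it by at most $H\rho=0.001$. This gives the bounds on $q_1(\rho)$, and shows that $q(s,\rho)\ge-1.1$ for all $s$. The bounds on $q$ follow from the bounds on its slope. ∎

Fix $K\ge\max(S_*+3,1/\rho)$ with $1.08^K\rho\ge1$.

**Definition.** A function $\mu\in C^1[0,T]$ with $\mu(0)=0$ is *admissible*, with height $L$ and time scale $\tau$, if the following hold.

- **(A1)** $L^{-K}\le\tau\le T\le1$, $\ |\mu|\le L=\max\mu$, and $|\dot\mu|\le KL/\tau$.
- **(A2)** There are times $\max(0,T-K\tau)\le t_0<t_1<T-\tau$ such that $\mu\le0.95L$ on $[0,t_0]$, $\ \mu\ge0$ on $[t_0,t_1]$, and $-0.1L\le\mu\le0$ on $[t_1,T-\tau]$.
- **(A3)** The function $q_0(t)=\mu(T-\tau+\tau t)/L$ satisfies the hypotheses of Lemma 4.1.

In particular $\mu(t_1)=0$. To an admissible $\mu$ we attach the program of Lemma 4.1. From now on we write $q$ in the original time variable:

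$$\partial_tq=\frac{\dot\mu}L+\frac1\tau\int_0^sW(s',q(s',t))\,ds'\quad\text{on }[t_1,T],\qquad q(s,t_1)=0. \tag{4.2}$$

On $[t_1,T-\tau]$ we have $q=\mu/L$, because $W$ vanishes for $m\ge-0.1$. On $[T-\tau,T]$, $q$ is the rescaled solution from Lemma 4.1.

**Lemma 4.2.** Let $\mu$ be admissible, with $L\ge1000$. Suppose that $\mu^+\in C^1[0,T]$, $\mu^+(0)=0$, and

$$|\dot\mu^+-\dot\mu|\le1\ \text{ on }[0,t_1],\qquad|\dot\mu^+-L\partial_tq(S,\cdot)|\le\frac L{1000K\tau}\ \text{ on }[t_1,T].$$

Then $-\mu^+$ is admissible on some interval $[0,T^+]$, with time scale $\rho\tau$ and height $L^+\in[1.08L,1.12L]$. Moreover $T-\tau\le t_0^+<T^+\le T$.

*Proof.* We have $|\mu^+|\le1.01L$ on $[0,T-\tau]$ and $|\mu^+-Lq(S,\cdot)|\le0.002L$ on $[t_1,T]$. So $L^+=\max(-\mu^+)$ lies in the stated range, and $|\mu^+|\le L^+$.

On $[T-\tau,T]$ we have $\dot\mu^+\le2HL/\tau$. On $[T-\tau+\rho\tau,T]$ we also have $\dot\mu^+\ge0.03L/\tau$. Call the latter interval the ascent.

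Let $t_0^+$ be the first time after $T-\tau$ at which $\mu^+=-L/2$. From then until the ascent begins, $\mu^+\le-L/2+2H\rho L<0$. Let $t_1^+$ and $t_2^+$ be the times in the ascent at which $\mu^+=0$ and $\mu^+=0.1L^+$. Put $T^+=t_2^++\rho\tau$. Since $\mu^+(T)\ge0.19L$, the slope bound gives $T^+\le T$.

Condition (A2) holds because $1.01L\le0.95L^+$ and $K\rho\ge1$. Condition (A3) holds because $\rho\tau\dot\mu^+/L^+\in[\rho/50,0.01]$ on the ascent. Finally, $|\dot\mu^+|\le2KL/\tau\le KL^+/(\rho\tau)$ and $\rho\tau\ge(L^+)^{-K}$, which gives (A1). ∎

## 5. Realizing a program by vorticity

We consider programs with at most 17 intervals, length at most $K$, and profiles from a fixed finite set. Constants are uniform over such programs. For a small $\varepsilon>0$, and for $L\ge1/\varepsilon$ and $\tau>0$, put

$$\Lambda=\frac L\varepsilon,\qquad\Omega=\frac{2\pi\varepsilon}{3\tau}.$$

Constants in this section do not depend on $\varepsilon$, $L$ or $\tau$.

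For $\Psi=x^{1/2}y^{3/2}f=e^{-2\zeta+m}f$, direct differentiation gives

$$\{\Psi,\partial_y^2\Psi\}=\mathcal Q(f):=(D_x+\tfrac12)f\,(D_y-\tfrac12)g-(D_y+\tfrac32)f\,(D_x+\tfrac12)g,$$

where $g=(D_y+\frac32)(D_y+\frac12)f$. If $f=c(\zeta)$ is periodic, both $D_x$ and $D_y$ act as $-\frac12\partial_\zeta$, and $\mathcal Q(c)=(\frac12\partial_\zeta-1)(cg)$. The mean of $\mathcal Q(c)$ therefore equals the mean of $\frac14(c'^2-3c^2)$. This is $-\frac34$ for $c=1$ and $+\frac34$ for $c=\cos3\zeta$. So the Lorentz force can create vorticity with either average sign.

Given a program, let $c_i=1$ on its negative intervals and $c_i=\cos3\zeta$ on its positive ones. Choose $\chi_i\in C_c^\infty(\Lambda I_i)$ with uniformly bounded derivatives, equal to $1$ at points of $\Lambda I_i$ at distance at least $1$ from the endpoints. Define

$$f=\sum_i\chi_i(\zeta)c_i(\zeta)h_i(m/L),\qquad\omega_*=\Omega\,\mathcal Q(f). \tag{5.1}$$

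Then $|\omega_*|_k\le C_k\Omega$ and $|\partial_m\omega_*|_k\le C_k\Omega/L$.

Write $\mathsf D=\partial_t-\dot\mu\,\partial_m$. We write the inverse flow of $V+(0,-\dot\mu)$, started at a time when $\mu=0$, as

$$\mathcal A(t,P)=P+(0,\mu(t))+\beta(t,P),\qquad\mathsf D\beta+V\cdot D\beta=-V, \tag{5.2}$$

with $\beta=0$ at the starting time.

**Lemma 5.1.** Let $\mu\in C^1[t_1,T]$, with $\mu(t_1)=0$, $|\mu|\le L$ and $T-t_1\le K\tau$. Let $q$ solve (4.2). Let $\omega$ solve the Euler equation in the strain $U_\mu$,

$$\mathsf D\omega+V[\omega]\cdot D\omega=0,\qquad\omega(t_1)=\omega_* .$$

If $\varepsilon$ is small, then on $[t_1,T]$

$$|\omega|_k\le C_k\Omega,\qquad|\partial_m\omega|_0\le C\varepsilon\Omega,\qquad|\beta^\zeta|_k+|D\beta|_k\le C_k\varepsilon,\qquad|\beta^m|\le CL, \tag{5.3}$$

$$\mu+\beta^m=Lq(\zeta/\Lambda,t)+O\big(\varepsilon(L+|m|)\big), \tag{5.4}$$

$$\dot\mu+\partial_xu_1(t,0)=L\,\partial_tq(S,t)+O(\varepsilon L/\tau). \tag{5.5}$$

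*Proof.* The smooth solution exists by the classical 2D Euler theory. Its support stays away from the axes, which are invariant. The Hölder transport estimate [21, Chapter 3] and Lemma 3.1(a) give, for $k\ge1$,

$$|\omega(t)|_k\le C_k\Omega+C_k\int_{t_1}^t|\omega|_1|\omega|_k .$$

Since $\Omega(T-t_1)\le C\varepsilon$, the case $k=1$ closes for small $\varepsilon$. The other cases follow by Gronwall's lemma.

Thus $|V^\zeta|_k+|DV|_k\le C_k\Omega$, and (5.2) gives the bounds on $\beta^\zeta$ and $D\beta$. The support of $\omega$ stays in $-1\le\zeta\le S\Lambda+1$. So $|V^m|\le C\Omega\Lambda\le CL/\tau$, and $|\beta^m|\le CL$. Differentiating $\omega=\omega_*\circ\mathcal A$ gives the bound on $\partial_m\omega$. This proves (5.3).

Define

$$\tilde q(s,t)=L^{-1}\Big(\mu(t)+\int_{t_1}^t\lambda(t',\Lambda s)\,dt'\Big).$$

Then $|\partial_s\tilde q|\le C$. Along a trajectory, $\zeta$ changes by $O(\varepsilon)$ and $m$ changes by $O(L)$. Integrating Lemma 3.1(b) along the trajectory gives (5.4) with $\tilde q$ in place of $q$. The derivative bounds for $\omega_*$ then give

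$$\omega(t,\zeta,m)=\omega_*\big(\zeta,L\tilde q(\zeta/\Lambda,t)\big)+O\big(\Omega(\varepsilon+|m|/L)\big).$$

Insert this in the definition of $\lambda$, and use $\int\operatorname{sech}^2(2m)\,dm=1$. On $\Lambda I_i$, away from the endpoints,

$$\omega_*(\zeta,L\tilde q)=\Omega\,h_i(\tilde q)^2\mathcal Q(c_i)+O(\Omega/L).$$

The function $h_i(\tilde q)^2$ has bounded total variation on $\Lambda I_i$. By integration by parts, replacing $\mathcal Q(c_i)$ by its mean changes the integral by $O(\Omega)$. The endpoint regions also contribute $O(\Omega)$. Since $\frac2\pi\cdot\frac34\Omega\Lambda=L/\tau$, we find

$$\lambda(t,\Lambda s)=\frac L\tau\Big(\int_0^sW(s',\tilde q(s',t))\,ds'+O(\varepsilon)\Big)$$

uniformly in $s$. So $\tilde q$ solves (4.2) with error $O(\varepsilon/\tau)$. Gronwall's lemma gives $|\tilde q-q|+\tau|\partial_t(\tilde q-q)|\le C\varepsilon$. This proves (5.4) and (5.5). ∎

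## 6. One magnetic layer

**Proposition 6.1.** There is a constant $C_1$ with the following property. Let $\gamma>0$, and let $\mu$ be admissible with $L$ sufficiently large depending only on $\gamma$. Then there is a regular pair $(u',b')$ on $[0,T]$, with zero initial velocity, satisfying (i)–(v).

(i) Its vorticity and flux function satisfy

$$\psi'_t+(U_\mu+u')\cdot\nabla\psi'=0,\qquad\omega'_t+(U_\mu+u')\cdot\nabla\omega'=\{\psi',\Delta\psi'\}+\mathcal R,\qquad|\mathcal R|\le e^{-\gamma L}.$$

(ii) The functions $\omega',\psi',\mathcal R$ are supported in $e^{-C_1L}\le|z|\le e^{C_1L}$, and $\|(u',b')\|_8\le e^{C_1L}$. For $|z|\ge e^{C_1L}$ and $i\le8$, we have $|\nabla^iu'|\le e^{C_1L}|z|^{-3-i}$.

(iii) At $t=0$ we have $\|\nabla b'\|_{L^\infty}+\|\nabla^2b'\|_{L^2}\le e^{-L/20}$.

(iv) $\Gamma(u',b')\le e^{-L/100}+C_1L\tau^{-1}\mathbf 1_{[t_0,T]}$.

(v) On $[0,t_1]$ we have $|\partial_xu_1'(t,0)|\le e^{-L/100}$. On $[t_1,T]$,

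$$|\dot\mu+\partial_xu'_1(t,0)-L\partial_tq(S,t)|\le\frac{L}{2000K\tau}.$$

*Proof.* Put $\kappa=1/30$. We write $g=\mathcal O(a)$ on a time interval if $|g(t)|_k\le L^{C_k}e^{-aL}$ there for every $k$. In this notation $C_k$ may depend on $\varepsilon$ and on the number of corrections made below, but not on $\mu$ or $L$. By (A1), factors of $\Omega$, $\Lambda$ and $1/\tau$ do not affect it. The parameter $\varepsilon$ will be fixed independently of $\gamma$.

**Step 1: the leading approximation.** Use the program attached to $\mu$, with $f$ and $\omega_*$ as in (5.1). Set

$$N(t)=\int_0^te^{2\mu},\qquad\theta^2=\frac{\Omega}{N(t_1)},\qquad\psi_0=\theta x^{1/2}y^{3/2}f .$$

The maximum of $\mu$ is attained before $t_1$, and $|\dot\mu|\le KL/\tau$. Hence $N(t_1)\ge e^{2L-2}\tau/(KL)$ and

$$\theta^2\le CL\tau^{-2}e^{-2L}. \tag{6.1}$$

On the support of $f$ we have $y\le x$ and $m\ge-0.45L$, so $|\nabla^i\psi_0|\le C_i\theta e^{-2\zeta+m}y^{-i}$. Therefore

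$$\|\nabla^2\psi_0\|_{L^\infty}\le C\theta e^{0.45L},\qquad\|\nabla^3\psi_0\|_{L^2}^2\le C\theta^2\int_{\operatorname{supp}f}e^{-4m}dP\le C\theta^2\Lambda e^{1.8L}.$$

This proves (iii) for the initial field $\nabla^\perp\psi_0$.

On $[0,t_1]$ define

$$\omega^0=\frac{N(t)}{N(t_1)}\,\omega_*(\zeta,m+\mu(t)),\qquad V^0=0,\qquad\beta^0=0.$$

On $[t_1,T]$ let $\omega^0$, $V^0=V[\omega^0]$ and $\beta^0$ be given by Lemma 5.1. Then $\omega^0=\mathcal O(0)$ on $[0,T]$, and (A2) gives $\omega^0=\mathcal O(3\kappa)$ on $[0,t_0]$.

Let $\mathcal A^0=P+(0,\mu)+\beta^0$, and let $m_0$ be its second component. Define

$$\Sigma_t=\big\{P:\mathcal A^0(t,P)\in[-1,S\Lambda+1]\times[-0.45L-1,-0.1L+1]\big\}.$$

For $t\in[t_0,t_1]$ this set lies in $\{m\le-0.1L+1\}$. So if $g=\mathcal O(a)$ is supported in $\Sigma_t$, Lemma 3.1(a) and (c) give

$$V[g]=\mathcal O(a)\ \text{ in general},\qquad V[g]=\mathcal O(a+\kappa)\ \text{ on }[t_0,t_1]. \tag{6.2}$$

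**Step 2: the Lorentz force.** Call $\omega$ *close* if it vanishes at $t=0$, is supported in $\Sigma_t$, and satisfies $\omega-\omega^0=\mathcal O(\kappa/2)$. For such $\omega$, let $\beta[\omega]$ solve (5.2) from time $0$ with $V=V[\omega]$.

By (6.2), $V[\omega]-V^0=\mathcal O(\kappa/2)$. In particular $\int_0^T|DV[\omega]|_k\le C_k$. Transport estimates then give $\beta[\omega]-\beta^0=\mathcal O(\kappa/2)$. For two close functions they give

$$|\beta[\omega](t)-\beta[\hat\omega](t)|_k\le C_k\int_0^t|V[\omega-\hat\omega]|_k . \tag{6.3}$$

For any $\beta=\beta^0+\mathcal O(\kappa/2)$, put $\psi=\psi_0\circ\mathcal A$ and $F[\beta]=\{\psi,\Delta\psi\}$. For large $L$, $\psi$ is supported in $\Sigma_t$. It has the form

$$\psi=\theta e^{-2\zeta+m_0}\tilde f,\qquad\tilde f=e^{-2\beta^\zeta+\beta^m-\beta^{0,m}}\,f\circ\mathcal A .$$

All norms $|\tilde f|_k$ and $|Dm_0|_k$ are bounded, and $\tilde f$ depends on $\beta$ in a Lipschitz way in these norms.

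Both $F[\beta]$ and $\nabla(b\cdot\nabla b)$, where $b=\nabla^\perp\psi$, are quadratic expressions in the $P$-derivatives of $\psi$ of order at most three. Their coefficients are multiples of $x^{-i}y^{i-4}$ with $1\le i\le3$. Put $d=m_0-m$ and

$$\Theta(t)=\sup_{\Sigma_t}\theta^2\big(e^{2d}+e^{4m_0-2d}\big).$$

The two summands correspond to $i=1$ and $i=3$. We obtain

$$|F[\beta]|_k+\|\nabla(b\cdot\nabla b)\|_{L^\infty}\le C_k\Theta,\qquad|F[\beta]-F[\hat\beta]|_k\le C_k\Theta\,|\beta-\hat\beta|_{k+4}. \tag{6.4}$$

Before $t_1$ we have $d=\mu$. After $t_1$, (5.4) and Lemma 4.1 give $-1.12L\le d\le0.22L$ on $\Sigma_t$, provided $\varepsilon$ is small. Thus $d\le L$ always, and $d\le0.95L$ outside $[t_0,t_1]$. Also $4m_0-2d\le1.84L+4$ always. By (6.1),

$$\Theta\le C(L/\tau)^2\ \text{ on }[0,T],\qquad\Theta\le C(L/\tau)^2e^{-3\kappa L}\ \text{ outside }[t_0,t_1]. \tag{6.5}$$

The same bounds show that $\{\psi,\partial_x^2\psi\}=\mathcal O(3\kappa)$ at all times.

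**Step 3: corrections.** For close $\omega$, define the residual

$$\mathcal R[\omega]=\mathsf D\omega+V[\omega]\cdot D\omega-F[\beta[\omega]].$$

Say that $\omega$ has *order $a$* if its residual is $\mathcal O(a+\kappa)$ on $[0,t_0]$ and $\mathcal O(a)$ on $[t_0,T]$.

The function $\omega^0$ has order $\kappa$. Indeed, on $[0,t_1]$,

$$\mathsf D\omega^0=\theta^2e^{2\mu}\mathcal Q(f)\circ\mathcal A^0,$$

which is exactly the $\partial_y^2$ part of $F[\beta^0]$. On this interval $V[\omega^0]$ and $\beta[\omega^0]$ are $\mathcal O(\kappa)$, and on $[0,t_0]$ they are $\mathcal O(3\kappa)$. On $[t_1,T]$ the residual is $-F=\mathcal O(3\kappa)$. The claim follows from (6.4) and (6.5).

Suppose $\omega$ is close and has order $a\ge\kappa$. Define $\varpi$ by $\varpi(0)=0$ and

$$\mathsf D\varpi+\mathbf 1_{t>t_1}\big(V^0\cdot D\varpi+V[\varpi]\cdot D\omega^0\big)=-\mathcal R[\omega].$$

This is a linear transport equation with a bounded perturbation in each Hölder space. Its solution is supported in $\Sigma_t$. On $[t_1,T]$, Lemma 3.1(a) and the bound on $\partial_m\omega^0$ in (5.3) give

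$$|V[\varpi]\cdot D\omega^0|_0\le C(\Omega+\varepsilon\Omega\Lambda)|\varpi|_0\le\frac{C\varepsilon L}\tau|\varpi|_0,$$

$$|V[\varpi]\cdot D\omega^0|_k\le C_k\Omega\big(|\varpi|_k+\Lambda|\varpi|_0\big).$$

By the first inequality, the Gronwall factor for $|\varpi|_0$ is $Ce^{C\varepsilon L}$. By the second, higher norms cost only a further power of $L$.

We now fix $\varepsilon$ so small that $C\varepsilon\le\kappa/4$, that the earlier smallness conditions hold, and that the error in (5.5) is at most $L/(4000K\tau)$.

The new residual $\mathcal R[\omega+\varpi]$ equals

$$(V[\omega]-V^0)\cdot D\varpi+V[\varpi]\cdot D\big(\omega+\varpi-\mathbf 1_{t>t_1}\omega^0\big)-\big(F[\beta[\omega+\varpi]]-F[\beta[\omega]]\big).$$

Using (6.2)–(6.5), we obtain the following exponents in the notation $\mathcal O(\cdot)$.

| Quantity | $[0,t_0]$ | $[t_0,t_1]$ | $[t_1,T]$ |
|---|---|---|---|
| $\varpi$ | $a+\kappa$ | $a$ | $a-\kappa/4$ |
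| $V[\varpi]$ and $\beta[\omega+\varpi]-\beta[\omega]$ | $a+\kappa$ | $a+\kappa$ | $a-\kappa/4$ |
| $V[\omega]-V^0$ | $\kappa/2$ | $\kappa$ | $\kappa/2$ |
| $\omega+\varpi-\mathbf 1_{t>t_1}\omega^0$ | $\kappa/2$ | $0$ | $\kappa/2$ |
| $\Theta$ | $3\kappa$ | $0$ | $3\kappa$ |
| $\mathcal R[\omega+\varpi]$ | $a+3\kappa/2$ | $a+\kappa$ | $a+\kappa/4$ |

The first row shows that $\omega+\varpi$ is close. The last shows that it has order $a+\kappa/4$. After a number of steps depending only on $\gamma$, we reach a close function $\omega'$ of order at least $\gamma+1$. Let $u'$ be its velocity, and let $\psi'=\psi_0\circ\mathcal A$ with $\beta=\beta[\omega']$. Then (i) holds for large $L$.

**Step 4: the remaining bounds.** The differences $\omega'-\omega^0$ and $\beta-\beta^0$ are $\mathcal O(\kappa/2)$. So, once $L$ is large depending on $\gamma$, the finitely many constants used in this step are independent of $\gamma$.

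We have $\Sigma_t\subset\{|P|\le CL\}$, so each physical derivative costs at most $e^{CL}$. The moments of $\omega'$ of order zero and one vanish by symmetry. These two facts give (ii).

By Lemma 3.1(d), the quantities $\nabla u'$, $D_x\nabla u'$ and $D_y\nabla u'$ are bounded by $CL/\tau$. On $[0,t_0]$ they are bounded by $L^Ce^{-L/60}$. The operator

$$b'\cdot\nabla=(xy)^{-1}(D_x\psi'\,D_y-D_y\psi'\,D_x)$$

has coefficients bounded by $C\theta e^{m_0}\le e^{-L}$. Together with (6.4) and (6.5), this gives (iv).

Finally, $\partial_xu_1'(t,0)=\lambda(t,+\infty)$. On $[0,t_1]$ this is at most $L^Ce^{-L/60}$ in absolute value, because $\omega'$ is small before $t_0$ and is supported in $|m|\ge0.1L-1$ on $[t_0,t_1]$. On $[t_1,T]$, use (5.5) and the closeness of $\omega'$. This gives (v). ∎

## 7. Proof of Theorem 1

Fix a constant $C_2\ge20(C_1K+1)$, large enough for the first stage below. A *stage of height $L$* is a regular solution of (1.1) on $[0,T]$ such that:

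- its history is admissible with height $L$;
- it is $(M,\sigma)$-controlled for some $\sigma$, with $M=e^{C_2L}$;
- its initial vorticity and magnetic field vanish on $|z|<1/M$.

Reflection in the diagonal $x=y$ preserves (1.1) and all our norms, and changes $\mu$ to $-\mu$.

### The first stage

Apply Lemma 5.1 with $\mu\equiv0$, $t_1=0$, $T=\tau=1$, and the following program. Start with an interval of length $0.01$ on which $W=-1$ for $|m|\le1$. This produces the path $-0.01t$. Continue with the program of Lemma 4.1 for $q_0=-0.1-0.01t$, translated by $+0.1$ in $m$. The final path is $q_1+0.1$.

We obtain a smooth Euler flow, that is, a solution of (1.1) with $b=0$. By (5.5), its history $\mu^+$ satisfies $|\dot\mu^+-L\dot q_1|\le L/(1000K)$. The choices of times in the proof of Lemma 4.2 show that, for large $L$, $-\mu^+$ is admissible on a subinterval, with time scale $\rho$ and height in $[0.98L,1.02L]$. In this case $-\mu^+\le L/2$ on all of $[0,t_0^+]$.

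The vorticity is supported in $|P|\le CL$. So $\Gamma\le CL$ by Lemma 3.1(d), and $\|u\|_8\le e^{CL}$. After reflection we have stages of arbitrarily large height, with $C_2$ fixed.

### The inductive step

Take a stage of large height $L$, and zoom by $r=e^{-C_3L}$, where $C_3$ is chosen below. Call the result $(U,B)$. It is still $(M,\sigma)$-controlled, and $\|(U,B)\|_8\le M^C$ by Lemma 2.1.

The open set on which both the vorticity and the field vanish is transported by the flow. So both vanish on $|z|<R:=1/(rM^2)$ for all $t\in[0,T]$. We take $C_3$ so large that $R\ge2M$. The velocity $U$ is harmonic on this ball, its linear part is $U_\mu$, and $|\nabla U|\le M$. Hence

$$|\nabla^i(U-U_\mu)|\le M^C/R\qquad\text{for }|z|\le M,\ i\le3. \tag{7.1}$$

Here and below, the exponents $C$ do not depend on $C_3$ or $\gamma$.

Take $(u',b')$ from Proposition 6.1 with $\gamma=C_3$, and set

$$\bar u=U+u',\qquad\bar b=B+b'.$$

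The fields $B$ and $b'$ have disjoint supports. Write $[v,w]=v\cdot\nabla w-w\cdot\nabla v$ and $v^\perp=(-v_2,v_1)$. The residuals in Proposition 2.2 can be taken to be

$$f=\nabla^\perp\Delta^{-1}\mathcal R+\omega'(U-U_\mu)^\perp+(\operatorname{curl}U)\,u'^\perp,\qquad g=[U-U_\mu,b']+[u',B].$$

Since $\mathcal R$ has mean zero and is supported in $|z|\le M$, its term has $L^2$ norm at most $M^Ce^{-\gamma L}$. The terms containing $U-U_\mu$ are estimated by (7.1). The remaining two terms are supported in $|z|\ge R$. By (2.1) and Proposition 6.1(ii), they and their first two derivatives are bounded by $M^C|z|^{-3}$. Thus

$$\|f\|_{L^2}+\|\langle z\rangle g\|_{H^2}\le M^C/R .$$

In the same way, the cross terms $(B\cdot\nabla)\nabla u'$ and $(b'\cdot\nabla)\nabla U$ are bounded by $M^C/R$. So

$$\Gamma(\bar u,\bar b)\le\Gamma(U,B)+\Gamma(u',b')+M^CR^{-1/2}.$$

Now fix $C_3$ large in terms of $C_2$ and $C_*$. Then Proposition 2.2 applies, with a fixed power of $M$ in place of $M$. It gives an exact solution $(u,b)$ on $[0,T]$, with data $(U(0),B(0)+b'(0))$, such that

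$$\|(u-\bar u,b-\bar b)\|_4\le e^{-L},\qquad\Gamma(u,b)\le\sigma^+:=\sigma+3e^{-L/100}+C_1L\tau^{-1}\mathbf 1_{[t_0,T]}. \tag{7.2}$$

By Proposition 6.1(v), its history $\mu^+$ satisfies the hypotheses of Lemma 4.2. More precisely,

$$|\dot\mu^+-\dot\mu|\le2e^{-L/100}\qquad\text{on }[0,t_1]. \tag{7.3}$$

So $-\mu^+$ is admissible on $[0,T^+]$, with height $L^+\ge1.08L$.

Put $M^+=e^{C_2L^+}\ge M^{1.08}$. For large $L$,

$$\int_0^T\sigma^+\le C_2L+1+C_1KL\le\log M^+,\qquad\sigma^+\le M^+,$$

$$\|(u,b)\|_4\le2M+1\le M^+,\qquad\|(u,b)(0)\|_8\le2M\le M^+ .$$

Also $\|\nabla b(0)\|_{L^\infty}\le1$, because the supports are disjoint. The initial vorticity and field vanish on $|z|<e^{-C_1L}$. After reflection and restriction to $[0,T^+]$, we therefore have a stage of height $L^+$.

The constant $C_3$ and the lower threshold for $L$ are the same at every step. The step can thus be repeated indefinitely.

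### The limiting data

Start from a first stage of large height $L_0$, iterate, and undo all zooms and reflections. We obtain regular solutions $(u_n,b_n)$ on $[0,T_n]$, with a common initial velocity $u_0$. Their histories $\mu_n$ are such that $(-1)^n\mu_n$ is admissible with height $L_n$ and time scale $\rho^{n+1}$. Moreover

$$L_{n+1}\ge1.08L_n,\qquad t_0^{(n)}<t_1^{(n)}\le t_0^{(n+1)}<T_{n+1}\le T_n,\qquad T_n-t_0^{(n)}\le K\rho^{n+1}.$$

So $t_0^{(n)}$ increases and $T_n$ decreases to a common limit $T_\infty\in(0,1]$.

Let $b^{(n)}$ be the increment of the initial field from stage $n$ to stage $n+1$. The total zoom factor at that step is

$$r_{n+1}=\exp\Big(-C_3\sum_{j\le n}L_j\Big)\ge e^{-14C_3L_n}.$$

The field $b^{(n)}$ is smooth and supported in $|z|\le r_{n+1}e^{C_1L_n}$. These radii are at most $1$ and tend to $0$. The norm $\|\nabla^2\cdot\|_{L^2}$ is invariant under zooms, so Proposition 6.1 gives

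$$\|\nabla^2b^{(n)}\|_{L^2}\le e^{-L_n/20},\qquad\|\nabla^3b^{(n)}\|_{L^2}\le e^{(C_1+14C_3)L_n}.$$

Choose $\alpha\in(0,1)$ with

$$\alpha\Big(C_1+14C_3+\frac1{20}\Big)\le\frac1{40}.$$

This choice does not depend on $L_0$. Interpolation and Poincaré's inequality give $\|b^{(n)}\|_{H^{2+\alpha}}\le Ce^{-L_n/40}$. Hence the series

$$b_0=\sum_{n\ge0}b^{(n)}$$

converges in $H^{2+\alpha}$, with norm at most $\delta$ if $L_0$ is large. It is a locally finite sum outside the origin. This proves assertions 1 and 2.

### Blow-up

Let $(u,b)$ be the maximal $H^{2+\alpha}$ solution with data $(u_0,b_0)$, and let $\mu$ be its history. Fix $T'<T_\infty$. By (7.2), $\Gamma(u_n,b_n)$ is bounded on $[0,T']$ uniformly in $n$. The identity

$$(\partial_t+u_n\cdot\nabla)\nabla b_n=(b_n\cdot\nabla)\nabla u_n+\nabla u_n\nabla b_n-\nabla b_n\nabla u_n$$

then bounds $\nabla b_n$ uniformly. By (1.2), $(u_n,b_n)$ is uniformly bounded in $H^{2+\alpha}$ on $[0,T']$. The local theory shows that $(u,b)$ exists on $[0,T']$ and that $\mu_n\to\mu$ uniformly there. Hence $T^*\ge T_\infty$.

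By (7.3), $|\mu-\mu_n|\le2\sum_{j\ge n}e^{-L_j/100}\le1$ on $[0,t_1^{(n)}]$. The function $(-1)^n\mu_n$ takes the value $L_n$ at some time $t_n^*\in[t_0^{(n)},t_1^{(n)}]$. Therefore

$$(-1)^n\int_0^{t_n^*}\partial_xu_1(t,0)\,dt\ \ge\ L_n-1\longrightarrow\infty,\qquad t_n^*\uparrow T_\infty .$$

Since $H^{2+\alpha}\subset C^1$, the solution cannot be continued to time $T_\infty$. Thus $T^*=T_\infty\le1$, and assertion 3 holds. ∎
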